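\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\JJ}{\mathcal J}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\title[Positivity of Futaki Invariants]{On the Positivity of the Futaki Invariants of Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Futaki invariant~\cite{Fu} obstructs the existence of K\"ahler-Einstein metrics on Fano manifolds. Ding and Tian~\cite{DT} extended it to singular varieties, and Tian~\cite{T1} defined K-stability by its sign on the degenerations of a given manifold. A K-stable Fano manifold is K\"ahler-Einstein~\cite{CDS,T2}.

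Throughout, $M\subset\PP^N$ is a smooth complex Fano complete intersection of dimension $n=N-s\geq2$, with equations $F_1,\dots,F_s$ of degrees $d_1,\dots,d_s\geq 2$. Put
\[
d=\prod d_i,\qquad D=\sum(d_i-1),\qquad m=n+1-D.
\]
Then $-K_M=mH$, where $H$ is the hyperplane class.

Suppose that a traceless linear vector field $X$ degenerates $M$ to a normal complete intersection in $\PP^N$, whose equations have weights $\kappa_1,\dots,\kappa_s$. The main theorem of Lu~\cite{Lu} evaluates the Futaki invariant as
\begin{equation}\label{lu}
\operatorname{Fut}(X)=m^nd\Big(-\sum\kappa_i+\frac m{n+1}\sum\frac{\kappa_i}{d_i}\Big).
\end{equation}
This formula was designed for testing K-stability. That test, however, involves all special degenerations~\cite{LX}, and their central fibers need not be complete intersections or lie in $\PP^N$.

In this paper we bound the Futaki invariant from below with no such assumption on the central fiber. A nontrivial special degeneration determines a divisorial valuation $v$ on $M$. By~\cite{Fj,Li}, its Futaki invariant is a positive multiple of
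\[
\beta(v)=A(v)-mS(v),
\]
where $A$ is the log discrepancy and $S>0$ is the expected vanishing order of $H$. Write $\delta(M)=\inf_v A(v)/(mS(v))$. Our main result is:

\begin{theorem}\label{main}
Suppose that $D^3\geq 9s^2(n+1)^2$. Then every divisorial valuation $v$ on $M$ satisfies
\[
\beta(v)\geq\frac1{25}\Big(\frac D{n+1}\Big)^2mS(v).
\]
In particular, the Futaki invariant of every nontrivial special degeneration of $M$ is positive, $M$ is uniformly K-stable, and $M$ admits a K\"ahler-Einstein metric.
\end{theorem}

\begin{cor}\label{hyp}
Every smooth Fano hypersurface in $\PP^{n+1}$ of degree $d\geq1+(3n+3)^{2/3}$ is K-stable.
\end{cor}

A different argument gives an estimate for hypersurfaces of all degrees.

\begin{theorem}\label{second}
Suppose that $s=1$, and let $H_0$ be any smooth hyperplane section of $M$. Then every divisorial valuation $v$ on $M$ satisfies
\[
\beta(v)\geq c\,\big(v(H_0)-S(v)\big),\qquad c=\frac{d-1}{d(n+1)-1}.
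\]
In particular, $\delta(M)>1-\frac1{m(n+1)}$.
\end{theorem}

\begin{cor}\label{cyc}
For $3\leq d\leq n+1$, every smooth hypersurface of the form $x_0^d=G(x_1,\dots,x_{n+1})$ is K-stable.
\end{cor}

Formula~\eqref{lu} was reproved or extended by Yotov~\cite{Yo}, Phong and Sturm~\cite{PS}, Arezzo and Della Vedova~\cite{AD}, and Takahashi~\cite{Ta}. These extensions still require a presentation of the central fiber by regular sections.

It is conjectured that every $M$ other than a quadric is K-stable (see~\cite{CDD,XZ}). Campo, DeVleming and Duarte Guerreiro~\cite{CDD} proved this for the general member of each family. For \emph{every} smooth member, the earlier results known to us are the following.

For hypersurfaces, Abban and Zhuang~\cite{AZ1,AZ2} cover $m\leq2$ and $n\geq m^3$, the case $m=1$ being due to Fujita. The strongest result is that of K.~Liu and H.~Xu~\cite{KLX}. It covers $n\leq2d$, all quartics, quintics with $n\leq 11$, and all cubics (for cubics see also the work of Kong, Shen, Zhao and Zhao and of Pan and Wu cited there). Corollary~\ref{hyp} replaces the linear bound $n\leq2d$ by $n+1\leq\frac13(d-1)^{3/2}$, which is a larger range for every $d\geq41$. The proportion of Fano degrees that are settled thus tends to $1$, rather than $\frac12$, as $n\to\infty$. Corollary~\ref{cyc} was known under a K-stability assumption on the branch divisor~\cite{LZ}.

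For $s\geq2$, the known cases were intersections of two quadrics~\cite{AGP} and various families of index one~\cite{Zh,AZ2,Hu}. For fixed $s$, Theorem~\ref{main} allows every index up to $n-O(n^{2/3})$. We do not prove the whole conjecture. For hypersurfaces of small degree, Theorem~\ref{second} falls short of $\delta\geq1$ by less than $\frac1{m(n+1)}$.

The main new step is in Section 3. There we compare $M$, along any subvariety of large dimension, with one explicit weighted complete intersection, to which Lu's computation applies. The join used for this was suggested by Pukhlikov's cone construction~\cite{Pu}, and the use of bases compatible with two filtrations comes from~\cite{AZ1}. Section 4 treats the other valuations by Nadel vanishing on a linear section, as in~\cite{Zh}. Theorem~\ref{second} is proved in Section 5 using the Gauss map.

\section{Preliminaries}

By a filtration of a finite dimensional vector space $V$ we mean a decreasing family of subspaces $V^t$, $t\in\mathbb R$, for which there are a basis $e_i$ and numbers $t_i$ with $V^t=\operatorname{span}\{e_i:t_i\geq t\}$. We call the basis \emph{adapted}, the $t_i$ the \emph{levels}, and their average the \emph{mean} $\mu(V)$. We use two standard facts.
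\begin{enumerate}
\item Any two finite chains of subspaces have a common adapted basis. Hence passing to the associated graded space of a second chain does not change the levels.
\item If the levels lie in $[-C,C]$ and $V'\subset V$ has dimension at least $(1-\varepsilon)\dim V$, then $|\mu(V')-\mu(V)|\leq2C\varepsilon$.
\end{enumerate}

Let $R=\bigoplus R_p$, with $R_p=H^0(M,pH)$, be the homogeneous coordinate ring. Our inequalities are homogeneous in $v$, so we may take $v=\ord_E$ for a prime divisor $E$ over $M$. Then $v$ filters $R_p$ with levels in $[0,Cp]$, and
\[
S(v)=\lim_{p\to\infty}\mu(R_p)/p.
\]
A \emph{$p$-basis type divisor} is $B=\frac1{p\dim R_p}\sum\{f_i=0\}$, where $(f_i)$ is a basis of $R_p$. An adapted basis gives $v(B)=\mu(R_p)/p$.

\begin{lemma}[{\cite[Corollary 3.6]{BJ}}]\label{bj}
For each $\varepsilon>0$ there is $p_0$ such that $v(B)\leq(1+\varepsilon)S(v)$ for all divisorial $v$ and all $p$-basis type divisors $B$ with $p\geq p_0$.
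\end{lemma}

For a log Fano pair, K-stability, uniform K-stability, the inequality $\delta>1$, and the positivity of $\beta$ on all divisorial valuations are equivalent~\cite{Fj,Li,BJ,LXZ}.

The next lemma is a weighted form of the computation of the $\theta$-invariant in~\cite[Theorem 5.1]{Lu}.

\begin{lemma}\label{mean}
Consider a polynomial ring whose variables have degrees $e_j\geq1$ and integer weights $w_j\geq0$. Let $\QQ$ be its quotient by a regular sequence of bihomogeneous elements of degrees $d_i$ and weights $\kappa_i$. Suppose that $\QQ$ is a domain of dimension $l+1$ and $\QQ_1\neq0$. Then
\[
\dim\QQ_p\sim\frac{\prod d_i}{\prod e_j}\cdot\frac{p^l}{l!},
\]
and the mean weight of $\QQ_p$ is
\[
\frac p{l+1}\Big(\sum\frac{w_j}{e_j}-\sum\frac{\kappa_i}{d_i}\Big)+o(p).
\]
\end{lemma}

{\bf Proof:} The dimensions and the total weights have generating functions $h(t,1)$ and $\partial_qh(t,1)$, where
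\[
h(t,q)=\frac{\prod(1-t^{d_i}q^{\kappa_i})}{\prod(1-t^{e_j}q^{w_j})}.
\]
Both sequences are eventually quasi-polynomial. They are nondecreasing, because multiplication by a nonzero variable of degree one is injective. So their leading coefficients are constant, and can be read from the poles at $t=1$.
\qed

We also need the following version of the Kempf-Ness criterion~\cite{KN}.

\begin{lemma}\label{kn}
Let $V$ and $W$ be irreducible unitary representations of a compact group, and let $\Phi:V^{\otimes\rho}\to W$ be a nonzero equivariant map. Suppose that $V$ and $W$ carry filtrations, not necessarily invariant, such that
\[
\Phi(V^{t_1}\otimes\cdots\otimes V^{t_\rho})\subset W^{t_1+\cdots+t_\rho-C}
\]
for all $t_1,\dots,t_\rho$. Then $\rho\,\mu(V)\leq\mu(W)+C$.
\end{lemma}

{\bf Proof:} Take adapted orthonormal bases $e_i$ and $e_j'$, with levels $t_i$ and $t'_j$. Give $(i_1,\dots,i_\rho,j)$ a probability proportional to $|\langle\Phi(e_{i_1}\otimes\cdots\otimes e_{i_\rho}),e_j'\rangle|^2$. Each marginal is the diagonal of an invariant Hermitian form, so it is uniform by Schur's lemma. On the support, $t_{i_1}+\cdots+t_{i_\rho}\leq t_j'+C$. Now take expectations.
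\qed

\section{An Estimate along Large Centers}

\begin{theorem}\label{large}
Let $e>s$ be an integer with $(s+1)e\leq N+1$. If the center of $v$ on $M$ has dimension at least $se-1$, then
\[
(n+1)S(v)\leq\frac{e-\sum1/d_i}{e-s}\,A(v).
\]
\end{theorem}

We first set up the comparison. Fix an irreducible subvariety $Z$ of the center with $\dim Z=se-1$. Let $T$ be its homogeneous coordinate ring and $K=\C(Z)$. Put $r=N+1-se\geq e$ and choose general vectors $q_1,\dots,q_r\in\C^{N+1}$. Let $T_0=\C[x_0,\dots,x_{se-1}]$ be generated by the linear forms vanishing on them. Projection from the span of the $q_j$ is finite on $Z$, so $T$ is a finite extension of $T_0$, of some rank $g$. Define
\[
\tilde R=T\otimes_{T_0}R=T[\lambda_1,\dots,\lambda_r]\Big/\Big(F_i\big(z+\textstyle\sum_j\lambda_jq_j\big)\Big)_{1\leq i\leq s},
\]
where $z$ is the tautological point of the cone over $Z$.

Choose $\zeta_1,\dots,\zeta_g\in T$, all of one degree $p_0$, forming a basis of $\Frac T$ over $\Frac T_0$. Since $R$ is a domain containing $T_0$, the map $\bigoplus\zeta_lR\to\tilde R$ is injective, and its cokernel is a finitely generated torsion $R$-module. Hence
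\begin{equation}\label{dimR}
\dim\tilde R_p\sim gd\,p^n/n!.
\end{equation}

Since $Z\subset M$, we have
\[
F_i\big(z+\textstyle\sum_j\lambda_jq_j\big)=\sum_jG_{ij}\lambda_j+O(\lambda^2),\qquad G_{ij}=dF_i(z)(q_j)\in T_{d_i-1}.
\]
At a fixed point of $Z$, the equations $G_{ij}=0$ with $j\leq e$ are $se$ independent linear conditions on $(q_1,\dots,q_e)$, because $M$ is smooth. As $\dim Z<se$, these $se$ forms have no common zero on $Z$. Therefore
\[
P=\C[G_{ij}:i\leq s,\ j\leq e]
\]
is a polynomial ring, and $T$ is finite over it of rank $g'=g\prod(d_i-1)^e$. Our model is
\[
\QQ=P[\lambda_1,\dots,\lambda_r]\Big/\Big(\textstyle\sum_{j\leq e}G_{ij}\lambda_j\Big)_{1\leq i\leq s}.
\]
Its spectrum is a vector bundle over the set $(\lambda_1,\dots,\lambda_e)\neq0$, and the remaining locus has smaller dimension because $e>s$. So $\QQ$ is a complete intersection domain of dimension $n+1$. Choose $\zeta'_1,\dots,\zeta'_{g'}\in T$, all of one degree $p_1$, forming a basis of $\Frac T$ over $\Frac P$. Put
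\[
\Gamma=\bigoplus_l\zeta_l'\QQ\subset\QQ\otimes_P\Frac T.
\]
By Lemma~\ref{mean},
\begin{equation}\label{dimG}
\dim\Gamma_p\sim gd\,p^n/n!.
\end{equation}

The agreement of \eqref{dimR} and \eqref{dimG} lets us replace $\tilde R$ by $\Gamma$, as follows. Work in the chart $x_0=1$. Let $\OO$ be the local ring of $\operatorname{Proj}\tilde R$ at the generic point of $\{\lambda=0\}\cong Z$. The map $Z\to\operatorname{Proj}T_0$ is generically \'etale, so $\operatorname{Proj}\tilde R\to M$ is \'etale at this point. Thus $v$ extends to a divisorial valuation, again written $v$, which is nonnegative on $\OO$ and has the same log discrepancy. The ring $\OO$ contains its residue field $K$. Since $\det(G_{ij})_{i,j\leq s}\neq0$, its completion is $K[[\lambda_{s+1},\dots,\lambda_r]]$.

Give a monomial $\lambda^\gamma$ in these parameters the order
\[
\nu=(\gamma_r,\gamma_{r-1},\dots,\gamma_{e+1},a),\qquad a=\gamma_{s+1}+\cdots+\gamma_e.
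\]
Compare orders lexicographically, and filter $\OO$ by the lowest order that occurs. The smallest nonzero order is $(0,\dots,0,1)$. Taking the classes of $\lambda_1,\dots,\lambda_s$ in that graded piece, we get
\[
\gr\OO=K[\lambda_{s+1},\dots,\lambda_r]=K[\lambda_1,\dots,\lambda_r]\Big/\Big(\textstyle\sum_{j\leq e}G_{ij}\lambda_j\Big)_{1\leq i\leq s}.
\]
So $\Gamma_p$ embeds in $\gr\OO$ as a graded subspace $\bigoplus_\nu\Gamma_{p,\nu}$. Let $V_p\subset\OO$ be the image of $\tilde R_p$. The space $\Gamma_p$ is spanned by monomials in $\lambda$ with coefficients in $T$, so $\Gamma_p\subset\gr V_p$. By \eqref{dimR} and \eqref{dimG}, both the kernel of $\tilde R_p\to V_p$ and the quotient $\gr V_p/\Gamma_p$ have dimension $o(p^n)$.

Filter $V_p$ by $\min(v,Cp)$, with $C$ as in Section 2. The subspace $\bigoplus\zeta_lR_{p-p_0}$ shows that $\dim V_p^t\geq g\dim R_{p-p_0}^t-o(p^n)$, uniformly for $0\leq t\leq Cp$. Hence the induced filtration on $\Gamma_p$, which respects the grading by $\nu$, satisfies
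\begin{equation}\label{low}
\mu(\Gamma_p)\geq pS(v)-o(p).
\end{equation}

The symmetry of the model allows us to pass from $\C$-bases to $K$-bases.

\begin{lemma}\label{rank}
Suppose that $\Gamma_{p,\nu}\neq0$, and let $\rho_\nu=\dim_K\gr_\nu\OO$. For every $\C$-subspace $U\subset\Gamma_{p,\nu}$,
\[
\frac{\dim_KKU}{\rho_\nu}\geq\frac{\dim U}{\dim\Gamma_{p,\nu}}.
\]
\end{lemma}

{\bf Proof:} Let $\operatorname{rk}U$ be the dimension of the span of $U$ over $\Frac P$. Since $\Frac T=K(x_0)$ has degree $g'$ over this field, $\operatorname{rk}U\leq g'\dim_KKU$. So it suffices to show that
\[
\psi(U)=\frac{\dim U}{\dim\Gamma_{p,\nu}}-\frac{\operatorname{rk}U}{g'\rho_\nu}\leq0.
\]
We have $\psi(U+U')+\psi(U\cap U')\geq\psi(U)+\psi(U')$. Hence there is a largest subspace $U$ on which $\psi$ is maximal.

The group $GL_e$ acts on $\QQ$, linearly on $\lambda_1,\dots,\lambda_e$ and dually on each row of $G=(G_{ij})_{j\leq e}$. The resulting action of $GL_e\times GL_{g'}$ on $\Gamma_{p,\nu}=\QQ_{p-p_1,\nu}\otimes\C^{g'}$ preserves $\psi$. Thus $U=U_0\otimes\C^{g'}$ with $U_0$ invariant under $GL_e$.

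If $U_0=0$, then $\psi(U)=0$. Otherwise, specialize $G$ to a general matrix. Apart from a fixed monomial in $\lambda_{e+1},\dots,\lambda_r$, the image of $U_0$ is a nonzero subspace of $\Sym^a(\ker G)^*$. It is invariant under the stabilizer of $G$, which acts on $\ker G$ as the full linear group. So the image is all of $\Sym^a(\ker G)^*$. Therefore $\operatorname{rk}U=g'\rho_\nu$ and $\psi(U)\leq0$.
\qed

\medskip
{\bf Proof of Theorem~\ref{large}:} For each $\nu$ with $\Gamma_{p,\nu}\ne0$, filter the $K$-space $\gr_\nu\OO$ by the spans $K\Gamma_{p,\nu}^t$. By Lemma~\ref{rank}, its mean is at least $\mu(\Gamma_{p,\nu})$.

Refine the order $\nu$ lexicographically to a monomial order. Choose an adapted $K$-basis of $\gr_\nu\OO$ whose lowest monomials are distinct, so that each monomial of order $\nu$ occurs once. A basis element of level $t$ is the initial form of an element of $\OO$ of value at least $t$, because $v$ is nonnegative on $K\subset\OO$. Let $f_\nu$ be the product of these $\rho_\nu$ lifts. For sufficiently divisible $L$, put
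\[
f=\prod_\nu f_\nu^{\,L\dim\Gamma_{p,\nu}/(\rho_\nu\dim\Gamma_p)}.
\]
Then $v(f)\geq L\mu(\Gamma_p)$.

Let $\lambda^\gamma$ be the lowest monomial of $f$. For $j>e$, the number $\gamma_j/L$ is the mean degree in $\lambda_j$ on $\Gamma_p$. For $s<j\leq e$, it is by symmetry the mean of $a/(e-s)$. The weight $a$ equals $1$ on $\lambda_1,\dots,\lambda_e$ and on each equation of $\QQ$. So Lemma~\ref{mean} gives
\begin{equation}\label{exps}
\frac{\gamma_j}{Lp}=o(1)+\frac1{n+1}\cdot
\begin{cases}
1,&j>e,\\[1mm]
\dfrac{e-\sum1/d_i}{e-s},&s<j\leq e.
\end{cases}
\end{equation}
The second value is the larger one.

By Dickson's lemma, there are positive integer weights for which $\lambda^\gamma$ is the only term of $f$ of least weight. Rescaling with these weights degenerates $f$ to this term. By semicontinuity, the log canonical threshold of $f$ at a general point of $Z$ is at least $1/\max\gamma_j$. Hence $v(f)\leq A(v)\max\gamma_j$. Combine this with \eqref{low} and \eqref{exps}, and let $p\to\infty$.
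\qed

\section{The Reduction to Isolated Centers}

\begin{prop}\label{crit}
Let $e$ be as in Theorem~\ref{large}, and let $k\geq1$ be an integer with $m+k\leq(n+1)(1-s/e)$. Put
\[
n'=n+2-se,\qquad\eta=\frac m{n'}\,d^{1/n'}\Big(1+\frac{se-1}k\Big).
\]
Then $\delta(M)\geq(m+k)/(m+k\eta)$.
\end{prop}

{\bf Proof:} Fix a rational number $0<\lambda<m+k$, and let $B$ be a $p$-basis type divisor with $p$ large. We claim that
\begin{equation}\label{lctB}
t:=\lct(M,B)\geq\frac\lambda{1+k\eta/m}.
\end{equation}
We may assume $t<\lambda$. By Theorem~\ref{large} and Lemma~\ref{bj}, the non-klt locus of $(M,\lambda B)$ has dimension at most $se-2$.

Choose a point $x$ at which $(M,tB)$ is not klt, and cut $M$ by $se-2$ general hyperplanes through $x$. We obtain a smooth complete intersection $M'$ of dimension $n'\geq2$ and degree $d$, not contained in the support of $B$. Let $B'=B|_{M'}$. By Bertini's theorem, the multiplier ideal $\JJ=\JJ(M',\lambda B')$ defines a finite scheme $\Sigma$. By the restriction theorem~\cite[\S9.5]{La}, $(M',tB')$ is not klt at $x$. So there is a divisorial valuation $w$ on $M'$, centered at $x$, with $A(w)\leq t\,w(B')$. The definition of $\JJ$ gives
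\begin{equation}\label{wJ}
w(\JJ)>\lambda w(B')-A(w)\geq(\lambda/t-1)A(w).
\end{equation}

Put $l=k+se-2$. The class $lH-K_{M'}-\lambda B'\equiv(m+k-\lambda)H$ is ample, so $H^1(M',\JJ(l))=0$ by Nadel vanishing. Since $M'$ is projectively normal, $\Sigma$ imposes independent conditions on forms of degree $l$. Its ideal sheaf in $\PP^N$ is therefore $(l+1)$-regular, and $\JJ(l+1)$ is globally generated. By B\'ezout's theorem, the Samuel multiplicity of $\JJ$ at $x$ is at most $d(l+1)^{n'}$. By the inequality of de Fernex, Ein and Musta\c t\u a~\cite{dFEM}, it is at least $(n'/\lct_x\JJ)^{n'}$. Thus
\[
\frac{w(\JJ)}{A(w)}\leq\frac1{\lct_x\JJ}\leq\frac{d^{1/n'}(l+1)}{n'}=\frac{k\eta}m.
\]
Together with \eqref{wJ}, this proves \eqref{lctB}.

Given $v$, take $B$ from a basis adapted to $v$. Then $A(v)\geq t\,\mu(R_p)/p$. Let $p\to\infty$ and then $\lambda\to m+k$.
\qed

\medskip
{\bf Proof of Theorem~\ref{main}:} Put $\tau=D/(n+1)<1$, so that $m=(1-\tau)(n+1)$. The hypothesis reads $s^2\leq\tau^2D/9$. In particular $D\geq9s$. Take
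\[
e=\lceil2s/\tau\rceil,\qquad k=\lfloor D/2\rfloor.
\]
Then
\[
se\leq\frac{2s^2}\tau+s^2\leq\frac{\tau(2+\tau)}9D\leq\frac{\tau D}3.
\]
So $e>s$ and $(s+1)e\leq N+1$. Also $(n+1)s/e\leq D/2$, so Proposition~\ref{crit} applies, and $n'\geq(1-\tau^2/3)(n+1)$. The three factors of $\eta$ satisfy
\begin{align*}
\log\frac m{n'}&\leq\log\frac{1-\tau}{1-\tau^2/3}\leq-\tau-\frac{\tau^2}6,\\
\frac{\log d}{n'}&\leq\frac{s\log(1+D/s)}{n'}\leq\frac{D\log10}{9n'}\leq\frac{7\tau}{18},\\
\log\Big(1+\frac{se-1}k\Big)&\leq\frac{2(se-1)}{D-1}\leq\frac{2se}D\leq\frac{4\tau}9+\frac{2\tau^2}9.
\end{align*}
The first line follows by comparing power series. The second uses the concavity of the logarithm and $D/s\geq9$. Adding them, we get $\log\eta\leq-\tau/6+\tau^2/18\leq-\tau/9$, and so $1-\eta\geq\tau/10$. Since $k\geq4D/9$ and $m+k\eta\leq n+1$,
\[
\delta(M)-1\geq\frac{k(1-\eta)}{m+k\eta}\geq\frac{2\tau^2}{45}\geq\frac{\tau^2}{25}.
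\]
This is the asserted bound on $\beta$. The other statements follow from the valuative criterion and~\cite{CDS,T2}.
\qed

\section{The Expansion along the Diagonal}

In this section $M=\{F=0\}\subset\PP^{n+1}$, and $H_0=M\cap\{x_0=0\}$ is smooth. Put $U=M\setminus H_0$ and $\xi_i=x_i/x_0$. Let $L_p=R_p/x_0^p\subset\C[U]$, filtered by $v$, and set
\[
S_0=S(v)-v(H_0),\qquad A_0=A(v)-m\,v(H_0).
\]
Then $\mu(L_p)=pS_0+o(p)$ and $\beta(v)=A_0-mS_0$.

By Euler's identity and the smoothness of $M$ and $H_0$, the forms $y_i=\partial F/\partial x_i$, $1\leq i\leq n+1$, have no common zero on $M$. They define a finite surjection $\gamma:M\to\PP^n$ of degree $g=d(d-1)^n$, and $R$ is free over $\C[y]$.

We will estimate in two ways the mean of
\[
W_p=\sum_iL_i\otimes L_{p-i}\subset\C[U\times U].
\]
Choose a basis $(f_\alpha)$ of $\C[U]$ containing an adapted basis of each $L_p$. The products $f_\alpha\otimes f_{\alpha'}$ lying in $W_p$ form a basis of it, and we give them the levels $v(f_\alpha)+v(f_{\alpha'})$. These levels are $O(p)$, and their sum is
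\[
2\sum_i(\dim L_{p-i}-\dim L_{p-i-1})\,\dim L_i\cdot\mu(L_i).
\]
It follows that
\begin{equation}\label{muW}
\lim_{p\to\infty}\frac{\mu(W_p)}p=2S_0\,\frac{\int_0^1x^{n+1}(1-x)^{n-1}dx}{\int_0^1x^n(1-x)^{n-1}dx}=\frac{2n+2}{2n+1}\,S_0.
\end{equation}

Now grade $W_p$ by the order of vanishing along the diagonal. The piece of order $a$ lies in $H^0(U,\Sym^a\Omega_U)$. With $b=p-a$, it contains the space $E_{a,b}$ of forms of degree $a$ in $d\xi_1,\dots,d\xi_{n+1}$ with coefficients in $L_b$. Writing $\theta_i$ for $d\xi_i$, we have
\begin{equation}\label{E}
\bigoplus_{a,b}E_{a,b}\cong R[\theta_1,\dots,\theta_{n+1}]\big/\big(\textstyle\sum y_i\theta_i\big).
\end{equation}
Indeed, the right side is free over the domain $\C[y,\theta]/(\sum y_i\theta_i)$, so it embeds in its tensor product with $\Frac R$. The ring \eqref{E} and the sequence $(W_p)$ both have Hilbert series $(1-t^d)^2/(1-t)^{2n+3}$. Hence $E_{a,b}$ is the whole piece of order $a$. We give it the filtration induced from $W_{a+b}$.

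\begin{lemma}\label{det}
Put $\rho=\binom{a+n-1}{n-1}$, $q=a\rho/n$ and $j=\rho b+q(d-1)$. Let $\sigma_i\in E_{a,b}^{t_i}$ for $1\leq i\leq\rho$, and let $\Delta$ be their determinant with respect to the monomials in $d\xi_1,\dots,d\xi_n$. Then $f=(y_{n+1}/x_0^{d-1})^q\Delta$ lies in $L_j$, and $v(f)\geq\sum t_i-qA_0$.
\end{lemma}

{\bf Proof:} Let $Q=\OO^{n+1}/\OO(-1)$ on $\PP^n$. It is generated by the $\theta_i$, and $\theta_1\wedge\cdots\wedge\theta_n=\pm y_{n+1}$ in $\det Q=\OO(1)$. The $x_0^b\sigma_i$ are sections of $\Sym^a\gamma^*Q\otimes\OO_M(b)$. Their determinant is the section $\pm x_0^jf$ of $\OO_M(j)$, so $f\in L_j$.

Take local coordinates $u_1,\dots,u_n$ at a general point of the divisor $E=\{u_1=0\}$ defining $v$. Expand $f_\alpha(u)f_{\alpha'}(u')$ in powers of $(u_1'-u_1)/u_1$ and $u_i'-u_i$, $i\geq2$. All coefficients have value at least $v(f_\alpha)+v(f_{\alpha'})$. So $\sigma_i$, written in terms of $du_1/u_1,du_2,\dots,du_n$, has coefficients of value at least $t_i$. The residue form
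\[
\omega=\frac{x_0^{d-1}}{y_{n+1}}\,d\xi_1\wedge\cdots\wedge d\xi_n
\]
has divisor $-mH_0$ on $M$. Its coefficient with respect to $\frac{du_1}{u_1}\wedge du_2\wedge\cdots\wedge du_n$ therefore has value $A_0$. The inequality follows from $\sigma_1\wedge\cdots\wedge\sigma_\rho=f\omega^q$.
\qed

\begin{prop}\label{up}
Fix $\varepsilon>0$. Uniformly for $a+b=p$ with $a,b\geq\varepsilon p$,
\[
\mu(E_{a,b})\leq pS_0+\frac an\big(\beta(v)+S_0\big)+o(p).
\]
\end{prop}

{\bf Proof:} After a general linear change of $x_1,\dots,x_{n+1}$, the fiber of $\gamma$ over $[0:\cdots:0:1]$ consists of $g$ reduced points $z_1,\dots,z_g\in U$. The functions $\zeta_i=y_i/y_{n+1}$, $i\leq n$, are local coordinates at each of them, and $\theta_1,\dots,\theta_n$ is a local frame of $\Omega_U$.

Grade $E_{a,b}$ and $L_j$ by the least order of vanishing at these points. The associated graded spaces lie in $\C[\zeta,\theta_1,\dots,\theta_n]^{\oplus g}$, and have the same means as before.

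For $h\geq0$, the space $V_{a,h}=H^0(\PP^n,\Sym^aQ\otimes\OO(h))$ is an irreducible representation of $SU(n+1)$, by the Borel-Weil theorem. It is therefore spanned by monomials in $\theta$ and $y$. Setting $y_{n+1}=1$ and $\theta_{n+1}=-\sum\zeta_i\theta_i$, we view it as a subspace of $\C[\zeta,\theta_1,\dots,\theta_n]$, graded by the degree in $\zeta$.

Fix $C$ and functions $\chi_l\in L_C$ with $\chi_l(z_{l'})=\delta_{ll'}$. Let $h=\lfloor(b-C)/(d-1)\rfloor$. If $\sigma\in V_{a,h}$ is homogeneous in $\zeta$, then $\chi_l\,(y_{n+1}/x_0^{d-1})^h\sigma$ lies in $E_{a,b}$. Its initial term is a nonzero multiple of $\sigma$ in the $l$-th place and is zero in the others. The same argument applies to $L_j$ with $h'=\rho h+q$, since $C\leq j-(d-1)h'\leq\rho(C+d)$. Thus
\[
V:=V_{a,h}^{\oplus g}\subset\gr E_{a,b},\qquad W:=V_{0,h'}^{\oplus g}\subset\gr L_j.
\]
From \eqref{E}, and the analogous presentation over $\C[y]$, we get
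\[
\dim E_{a,b}\sim\frac{d\,(ab)^{n-1}(b+(d-1)a)}{n!\,(n-1)!},\qquad
\dim V_{a,h}\sim\frac{(ah)^{n-1}(a+h)}{n!\,(n-1)!}.
\]
So $\dim V\sim\dim E_{a,b}$. Likewise $\dim W\sim\dim L_j$, because $(d-1)h'\sim j$. Hence
\begin{equation}\label{VW}
\mu(V)=\mu(E_{a,b})+o(p),\qquad\mu(W)=jS_0+o(j).
\end{equation}

Let $\Phi:V^{\otimes\rho}\to W$ be the determinant, taken in each of the $g$ places. It is nonzero because $\Sym^aQ\otimes\OO(h)$ is globally generated. It is equivariant under $SU(n+1)^g\rtimes\mathfrak S_g$, which acts irreducibly on both $V$ and $W$.

Homogeneous elements of $V^{t_1},\dots,V^{t_\rho}$ are initial terms of elements $\sigma_i\in E_{a,b}^{t_i}$. If their image under $\Phi$ is nonzero, it is the initial term of $\Delta$ in Lemma~\ref{det}. This differs from the initial term of $f$ by a fixed nonzero scalar in each place. Transport the filtration of $W$ by this automorphism, which does not change its mean. Lemmas~\ref{det} and~\ref{kn} then give $\rho\,\mu(V)\leq\mu(W)+qA_0$. By \eqref{VW},
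\[
\mu(E_{a,b})\leq bS_0+\frac an\big(A_0+(d-1)S_0\big)+o(p).
\]
This is the assertion, since $m=n+2-d$.
\qed

\medskip
{\bf Proof of Theorem~\ref{second}:} By Lemma~\ref{mean}, the mean of $a$ on the degree $p$ part of \eqref{E} is $\frac{n+1-1/d}{2n+1}\,p+o(p)$. The pieces with $\min(a,b)<\varepsilon p$ account for a fraction $O(\varepsilon)$ of the dimension, and their levels are $O(p)$. Average Proposition~\ref{up}, let $p\to\infty$ and then $\varepsilon\to0$, and compare with \eqref{muW}. We obtain
\[
\frac{2n+2}{2n+1}\,S_0\leq S_0+\frac{n+1-1/d}{2n+1}\cdot\frac{\beta(v)+S_0}n.
\]
This is equivalent to $\beta(v)\geq-cS_0$. For general $H_0$ we have $v(H_0)=0$, so $A(v)\geq(m-c)S(v)$. Finally, $c<1/(n+1)$.
\qed

\medskip
{\bf Proof of Corollary~\ref{cyc}:} The hypersurface $M$ is the cyclic cover of $\PP^n$ branched along the smooth divisor $B=\{G=0\}\cong H_0$. Let $u$ be a divisorial valuation on $\PP^n$, and let $v$ extend it to $M$. Then
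\[
v(H_0)=u(B)/d,\qquad A(v)=A(u)-(1-1/d)\,u(B).
\]
Also $S(v)\geq S(u)$, because $R$ is free over $\C[x_1,\dots,x_{n+1}]$ with basis $1,x_0,\dots,x_0^{d-1}$. So Theorem~\ref{second} gives
\begin{equation}\label{pair}
A(u)-(n+1)S(u)\geq t\,\big(u(B)-dS(u)\big)
\end{equation}
for $t=(d-1+c)/d$.

Since $B$ is smooth of degree at least three, it is GIT stable. By~\cite[Theorem 1.4]{ADL}, the pair $(\PP^n,tB)$ is then K-stable for small rational $t>0$, so \eqref{pair} holds strictly for such $t$. By linearity it holds strictly for $t=1-1/d$. Thus $(\PP^n,(1-1/d)B)$ is K-stable. K-polystability passes to finite Galois crepant covers~\cite{LZ}, so $M$ is K-polystable. Its automorphism group is finite, and hence it is K-stable.
\qed

\section{Examples}

\begin{ex}
Smooth Fano hypersurfaces of degree $101$ are K-stable for $n\leq332$, by Corollary~\ref{hyp}. The bound of~\cite{KLX} is $n\leq202$. Proposition~\ref{crit} also gives new cases in lower degree. For $d=20$ and $n=41$, the choice $e=4$, $k=8$ gives
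\[
\eta=\tfrac{23}{39}\cdot20^{1/39}\cdot\tfrac{11}8<0.88,
\]
so these hypersurfaces are K-stable.
\end{ex}

\begin{ex}
Let $s=2$ and $d_1+d_2=102$. By Theorem~\ref{main}, every smooth complete intersection of this type with $100\leq n\leq165$ is K-stable. The index takes all values from $1$ to $66$.
\end{ex}

The last example has a generalized Eckardt point, as studied in~\cite{AZ1}.

\begin{ex}
Let $F=x_0^{d-1}x_1+x_1^d+\cdots+x_{n+1}^d$, and let $v$ be the order of vanishing at $[1:0:\cdots:0]$. Then $A(v)=n$, and the coordinates have values $0,d,1,\dots,1$. Lemma~\ref{mean}, applied to the initial form of $F$, gives $S(v)\geq(n+d-1)/(n+1)$. Hence
\[
\delta(M)\leq1+\frac{(d-1)(d-2)}{m(n+d-1)}.
\]
For $d\leq n/2$ this is at most $1+2D^2/(n+1)^2$. So the factor $D^2/(n+1)^2$ in Theorem~\ref{main} has the correct order of magnitude.
\end{ex}

\end{document}
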